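# Cutoff for random-walk Metropolis, and the 0.234 rule for mixing times

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the random-walk Metropolis algorithm for an arbitrary strongly log-concave target on $\mathbb R^n$ with bounded condition number. We assume neither product structure nor a bound on third derivatives. We prove total-variation cutoff at a time of order $n\log n$, with window $O(n\log\log n)$. The cutoff time is determined by an $n$-dimensional version of the nonlinear diffusion of Jourdain, Lelièvre and Miasojedow. From a typical starting point, acceptance rate $0.234$ asymptotically minimizes the total-variation mixing time among all proposal variances. For worst-case starting points this fails even for the standard Gaussian, where the optimal rate is $0.355$.

## 1. Introduction

Let $\pi\propto e^{-U}$ be a probability measure on $\mathbb R^n$, and let $Z$ have the standard Gaussian law $\gamma$. From a point $x$, random-walk Metropolis (RWM) proposes $x+\sigma Z$ and accepts with probability $1\wedge e^{U(x)-U(x+\sigma Z)}$. Write $P$ for its kernel, and set
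$$d_x(k)=\|\delta_xP^k-\pi\|_{\rm TV},\qquad t_{\rm mix}(x,\varepsilon)=\min\{k:d_x(k)\le\varepsilon\}.$$
The basic questions are how large $t_{\rm mix}$ is and which $\sigma$ minimizes it.

### 1.1 Previous results

*Scaling limits.* For product targets at stationarity, Roberts, Gelman and Gilks [17] showed that one coordinate converges to a Langevin diffusion whose speed is maximal at acceptance rate $0.234$. Following the Gaussian analysis in [7], Jourdain, Lelièvre and Miasojedow [9] removed stationarity and obtained a nonlinear diffusion. They studied its long-time behaviour in [10]. There are extensions to changes of measure from a Gaussian [11, 13], and to dependent targets under structural conditions [21]. These results concern weak limits over $O(n)$ steps, convergence of single coordinates [18], or the expected squared jump. They do not determine $t_{\rm mix}$.

*Mixing bounds.* For well-conditioned log-concave targets, the work [6, 8] culminated in that of Andrieu, Lee, Power and Wang [2]. For $\sigma\asymp n^{-1/2}$, they proved that the spectral gap has order $1/n$ and that $O(n\log n)$ steps suffice from a feasible start. The constants are not sharp, so these bounds cannot identify the best $\sigma$.

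*Cutoff.* Cutoff criteria are known for the Langevin diffusion, the proximal sampler, and chains satisfying curvature or local concentration hypotheses [14, 15, 16, 19]. For the independence sampler, see [5]. To my knowledge, neither cutoff nor the leading constant of the mixing time was known for RWM, even for the standard Gaussian.

### 1.2 Results

Fix $K\ge2$. Throughout we assume
$$U\in C^2(\mathbb R^n),\qquad {\rm Id}\preceq\nabla^2U\preceq K\,{\rm Id},\qquad U(0)=0,\quad\nabla U(0)=0. \tag{A}$$
After translation and scaling, this covers every strongly convex $C^2$ potential with condition number at most $K$. Put
$$I=\pi(|\nabla U|^2)=\pi(\Delta U)\in[n,Kn],\qquad \sigma=\ell/\sqrt n,\qquad h=\sigma^2/2 .$$
Let $\Phi$ and $\phi$ be the standard normal distribution function and density. For $q\ge0$, $r>0$ and $W\sim N(r,2q)$, define
$$\alpha(q,r)=\mathbb E[1\wedge e^{-W}],\qquad \theta(q,r)=\frac{2\,\mathbb E[e^{-W};W>0]}{\alpha(q,r)} .$$
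Consider the following nonlinear equation in $\mathbb R^n$, with $Y_0=x$:
$$dY_t=-\theta(m_t)\nabla U(Y_t)\,dt+\sqrt2\,dB_t,\qquad m_t=\big(h\,\mathbb E|\nabla U(Y_t)|^2,\ h\,\mathbb E\Delta U(Y_t)\big). \tag{1.1}$$
It has a unique solution (Lemma 4). For a product target and $x=(y,\dots,y)$, each coordinate solves the equation of [9] in the time variable $ds=2\,dt/(\ell^2\alpha(m_t))$. With $W_2$ the quadratic Wasserstein distance, set
$$\tau(x)=\inf\{t:W_2({\rm Law}(Y_t),\pi)\le1\}.$$

**Theorem 1 (cutoff).** *There is $C=C(K)$ such that the following holds for $n\ge C$, $\ell\in[1/K,K]$ and $|x|\le K\sqrt n$. Let*
$$k_*(x)=\frac{\tau(x)}{\sigma^2\,\Phi(-\sigma\sqrt I/2)} .$$
*Then*
$$\begin{aligned}d_x(k)&\ge1-C/\log n&&\text{for }k\le k_*(x)-Cn\log\log n,\\ d_x(k)&\le C/\log n&&\text{for }k\ge k_*(x)+Cn\log\log n .\end{aligned}\tag{1.2}$$
*Moreover, $C^{-1}n\log n\le\sup_{|x|\le K\sqrt n}k_*(x)\le Cn\log n$. In particular, the worst-case distance over this ball has cutoff.*

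Some restriction on $x$ is necessary, because $\sup_{x\in\mathbb R^n}d_x(k)=1$ for every $k$.

Next let $\mu_t^x$ be the law of the ordinary Langevin diffusion $dY=-\nabla U(Y)dt+\sqrt2\,dB$ started at $x$. Define
$$T_\pi=\inf\Big\{t:\int W_2(\mu^x_t,\pi)\,\pi(dx)\le1\Big\}.$$
This number does not depend on $\sigma$.

**Theorem 2 (the 0.234 rule).** *For $n\ge C$ we have $C^{-1}\log n\le T_\pi\le C\log n$.*

*(a) For $\ell\in[1/K,K]$ and all $x$ in a set of $\pi$-measure at least $1-1/n$, the bounds (1.2) hold with $T_\pi$ in place of $\tau(x)$.*

*(b) Take any sequence of potentials satisfying (A), with $n\to\infty$, and any proposal scales with $\sigma\sqrt I\to s\in[0,\infty]$. Then the stationary acceptance rate tends to $2\Phi(-s/2)$. For each $\varepsilon\in(0,1)$ and $x\sim\pi$,*
$$\frac{t_{\rm mix}(x,\varepsilon)}{I\,T_\pi}\longrightarrow\frac1{s^2\,\Phi(-s/2)}\quad\text{in probability},$$
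*where the limit is $+\infty$ for $s\in\{0,\infty\}$.*

The function $s^2\Phi(-s/2)$ is the one optimized in [17]. The limit is therefore smallest at $s\approx2.38$, which corresponds to acceptance rate $0.234$. The optimal mixing time is approximately $1.51\,I\,T_\pi$.

Both theorems rest on an approximation of the whole state vector, valid beyond the mixing time. Let $X_j$ be the position of RWM after $j$ *accepted* moves.

**Theorem 3 (strong approximation).** *Under the hypotheses of Theorem 1, RWM and the solution of (1.1) can be coupled so that, with probability at least $1-C/\log n$,*
$$|X_j-Y_{jh}|\le\log^4n\qquad\text{for all }j\le n\log^2n .$$

The norm here is the unnormalized Euclidean norm, in which typical distances have order $\sqrt n$.

**Corollary (explicit constants).** *Fix $\ell\in[1/K,K]$ and $\varepsilon\in(0,1)$.*

*(a) Let $U=\sum_iV(x_i)$ with $V$ fixed. Let $\lambda_1$ be the spectral gap of $f\mapsto f''-V'f'$, and let $I_1=I/n$. Outside a set of $\pi$-measure $1/n$,*
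$$t_{\rm mix}(x,\varepsilon)=\frac{n\log n}{2\lambda_1\ell^2\,\Phi(-\ell\sqrt{I_1}/2)}+O(n\log\log n).$$

*(b) Let $U=|x|^2/2$ and $\rho_\ell=1+\frac{\ell^2}4-\frac{\ell\phi(\ell/2)}{2\Phi(-\ell/2)}$. Then*
$$\sup_{|x|\le K\sqrt n}t_{\rm mix}(x,\varepsilon)=\frac{n\log n}{2\ell^2\,\Phi(-\ell/2)\min(1,2\rho_\ell)}+O(n\log\log n).$$
*The leading term is minimized at the unique root $\ell\approx1.85$ of $\rho_\ell=1/2$, where the acceptance rate is approximately $0.355$.*

Convexity is essential to our proof, whereas the finite-time limit in [9] does not need it. We do not claim that the factor $\log\log n$ is sharp. For an individual starting point, (1.2) gives cutoff whenever $\tau(x)\gg\log\log n$.

### 1.3 Method and conventions

An accepted move resembles a Langevin step whose drift is multiplied by a factor $\theta$. This factor depends on $|\nabla U|^2$ and $\Delta U$ at the current point, which creates two difficulties.

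First, $\Delta U$ has no quantitative regularity. It is, however, the divergence of a Lipschitz field, and the diffusion smooths such functions at the rate we need (Lemma 3).

Second, a Gronwall bound on the feedback through $\theta$ loses a power of $n$ by the mixing time. We show that the feedback cancels to first order if distances are measured on the *graph* of $U$ (Proposition 9).

Constants $c,C>0$ and those in $O(\cdot)$ depend only on $K$, and $n$ is large in terms of $K$. Until Section 7 we assume $\ell\in[1/K,K]$ and $|x|\le K\sqrt n$, so $h\asymp1/n$. We write
$$L=\log n,\quad J=\lfloor nL^2\rfloor,\quad t_j=jh,\quad\omega(t)=(n(t\wedge1))^{-1/2},\quad\omega_j=((j+1)\wedge n)^{-1/2}.$$
Thus $\omega(t_j)\asymp\omega_j$ for $j\ge1$, and $\sum_{j\le J}\omega_j^2\le CL^2$. An event is *overwhelming* if its probability is at least $1-e^{-cL^2}$. Intersections of polynomially many such events are overwhelming.

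We write $H$ for relative entropy and use the following standard facts [4]. The measures $\gamma$ and $\pi$ satisfy the Poincaré and logarithmic Sobolev inequalities with the Gaussian constants. A logarithmic Sobolev inequality (LSI) with constant $C$ implies Gaussian concentration of Lipschitz functions and Talagrand's inequality $W_2^2\le C'H$.

We also use the mixing bound of [2, Section 5], in the following form. If $d\mu/d\pi\le e^M$ with $M\ge2$, and $\delta\in(0,1)$, then
$$\|\mu P^k-\pi\|_{\rm TV}\le\delta\qquad\text{for }k\ge C\big(M+n\log M+n\log(1/\delta)\big). \tag{1.3}$$

## 2. Preliminaries

Set $\psi(q,r)=r-q\,\theta(q,r)$. Most of the next lemma appears in [9, 10] in different notation.

**Lemma 1.** *The functions $\alpha,\theta$ are smooth and positive on $[0,\infty)\times(0,\infty)$. They satisfy*
$$\theta\le2,\qquad\partial_r\theta\ge0,\qquad\theta(q,q)=1,\qquad\alpha(q,q)=2\Phi(-\sqrt{q/2}).$$
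*We have $\psi=(r-q)\rho$ with $\rho$ smooth and positive. If $g\in\mathbb R^n$, $q=|g|^2/2$, and $\xi^\circ$ has density $(1\wedge e^{-g\cdot z-r})/\alpha$ with respect to $\gamma$, then $\mathbb E\xi^\circ=-\theta g/2$.*

*Proof.* For $q>0$,
$$\mathbb E[e^{-W};W>0]=e^{q-r}\,\Phi\Big(\frac{r-2q}{\sqrt{2q}}\Big),\qquad\mathbb P(W\le0)=\Phi\Big(\frac{-r}{\sqrt{2q}}\Big). \tag{2.1}$$
Both expressions extend smoothly to $q=0$ because $r>0$, and they give the diagonal values. The number $\theta/2$ is the mass of $(0,\infty)$ under the density proportional to $(1\wedge e^{-w})e^{-(w-r)^2/4q}$. This family has a monotone likelihood ratio in $r$, so $\partial_r\theta\ge0$.

Gaussian integration by parts gives the formula for $\mathbb E\xi^\circ$, and hence $\alpha\psi=\mathbb E[W(1\wedge e^{-W})]$. The density $f$ of $W$ satisfies $f(-w)=e^{-rw/q}f(w)$. Therefore
$$\alpha\psi=\int_0^\infty wf(w)\,(e^{-w}-e^{-rw/q})\,dw .$$
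So $\psi$ has the sign of $r-q$, and $\partial_r\psi>0$ on the diagonal. Finally, $\psi(0,r)=r$. ∎

These functions will be evaluated on compact sets depending only on $K$. Put $m_*=(hI,hI)$ and $\alpha_*=\alpha(m_*)$. Then $h\alpha_*=\sigma^2\Phi(-\sigma\sqrt I/2)$.

**Lemma 2 (singular Gronwall inequality).** *If $0\le y_k\le A\omega_k+Cn^{-1/2}\sum_{j<k}\omega_{k-j}y_j$ for $0\le k\le k_0$, then $y_k\le2A\omega_ke^{C'k/n}$ in the same range.*

*Likewise, if $y$ is bounded and $0\le y(t)\le At^{-1/2}+C\int_0^t(t-u)^{-1/2}y(u)\,du$ on $(0,2]$, then $y(t)\le C'At^{-1/2}$.*

*Proof.* Splitting the sum at $j=k/2$ shows that, for $1\le b\le n$,
$$n^{-1/2}\sum_{j<k}\omega_{k-j}\,\omega_j\,e^{-b(k-j)/n}\le Cb^{-1/2}\omega_k .$$
Take $b$ to be a large constant and bound $\max_k y_ke^{-bk/n}/\omega_k$. The continuous case is the same, with weight $t^{-1/2}e^{bt}$. ∎

Now let $\vartheta:[0,\infty)\to[0,2]$ be continuous and deterministic. Let $Q_{s,t}$ be the transition operators of
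$$dY_t=-\vartheta_t\nabla U(Y_t)\,dt+\sqrt2\,dB_t . \tag{2.2}$$
Call $\varphi$ a *normalized divergence* if $\varphi=n^{-1}{\rm div}F$ for a $C^1$ field $F$ with ${\rm Lip}\,F\le C$. An example is $h\Delta U$.

**Lemma 3.** *Let $s<t$. Let $f$ be Lipschitz, $F$ a Lipschitz $C^1$ field, and $\varphi$ a normalized divergence.*

*(a) ${\rm Lip}(Q_{s,t}f)\le{\rm Lip}f$. If $\vartheta\ge c$, each measure $Q_{s,t}(y,\cdot)$ satisfies an LSI with constant $C$.*

*(b) $n^{-1}|Q_{s,t}({\rm div}F)|\le C\omega(t-s)\,(Q_{s,t}|F|^2)^{1/2}$.*

*(c) ${\rm Lip}(Q_{s,t}\varphi)\le C\omega(t-s)$.*

*(d) ${\rm Lip}(\nabla Q_{s,t}f)\le C\sqrt n\,\omega(t-s)\,{\rm Lip}f$.*

*(e) If $Y'$ solves (2.2) with another coefficient $\vartheta'$, then*
$$|\mathbb E\varphi(Y'_t)-\mathbb EQ_{s,t}\varphi(Y'_s)|\le C\int_s^t\omega(t-u)\,|\vartheta'_u-\vartheta_u|\,\mathbb E|\nabla U(Y'_u)|\,du .$$

*Proof.* Mollifying $U$, $f$ and $F$ preserves the Hessian and Lipschitz bounds, and all conclusions pass to the limit. So we may assume that the higher derivatives exist and are bounded.

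(a) Synchronous coupling gives $|\nabla Q_{s,t}f|\le e^{-\int_s^t\vartheta}\,Q_{s,t}|\nabla f|$. The LSI follows by the Bakry–Émery interpolation.

(b) We use an integration by parts formula of the type in [20]. Put $\delta=(t-s)\wedge1$ and $s'=t-\delta$. Apply Girsanov's theorem to $Y_u+\epsilon v(u-s')/\delta$ on $[s',t]$, and differentiate at $\epsilon=0$. This gives $\mathbb E\,\partial_vf(Y_t)=\mathbb E[f(Y_t)\,v\cdot M]$, where
$$M=\frac1{\sqrt2\,\delta}\int_{s'}^t\big({\rm Id}+(u-s')\vartheta_u\nabla^2U(Y_u)\big)\,dB_u .$$
Hence $\mathbb E\,{\rm div}F(Y_t)=\mathbb E[F(Y_t)\cdot M]$. Since $\mathbb E|M|^2\le Cn/\delta$, Cauchy–Schwarz gives (b).

(c), (d) By (a) and the semigroup property, we may assume $t-s\le1$. Differentiating the backward equation gives, for a unit vector $v$,
$$\partial_vQ_{s,t}f=Q_{s,t}\partial_vf-\int_s^t\vartheta_u\,Q_{s,u}\big(v\cdot\nabla^2U\,\nabla Q_{u,t}f\big)\,du . \tag{2.3}$$
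For $f=\varphi$ we have $\partial_v\varphi=n^{-1}{\rm div}(\partial_vF)$ with $|\partial_vF|\le C$. By (b), the first term is at most $C\omega(t-s)$ in absolute value. Gronwall's lemma now gives (c).

For (d), apply the standard Bismut bound ${\rm Lip}(Q_{s,u}G)\le C\|G\|_\infty(u-s)^{-1/2}$ to each term of (2.3).

(e) Apply Itô's formula to $Q_{u,t}\varphi(Y'_u)$ and use (c). ∎

## 3. The nonlinear equation

**Lemma 4.** *Equation (1.1) has a unique solution. It satisfies $\theta(m_t)\ge c_0$ for some $c_0=c_0(K)\in(0,1]$, and $|m_t-m_*|\le Ce^{-ct}$. With $\nu_t={\rm Law}(Y_t)$,*
$$W_2(\nu_t,\pi)\le Ce^{-c(t-s)}\,W_2(\nu_s,\pi)\qquad(0\le s\le t). \tag{R}$$

*Proof.* Given $\vartheta$, define $m^\vartheta$ as in (1.1) from the solution of (2.2). Use synchronous coupling for its first component and Lemma 3(e) for its second. On any interval $[0,T]$ this gives
$$|m_t^\vartheta-m_t^{\vartheta'}|\le C_T\int_0^t(t-u)^{-1/2}|\vartheta_u-\vartheta'_u|\,du .$$
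So $\vartheta\mapsto\theta(m^\vartheta)$ is a contraction of $C([0,T];[0,2])$ in an exponentially weighted supremum norm. This proves existence and uniqueness.

By Itô's formula, $h\frac d{dt}\mathbb EU(Y_t)=\psi(m_t)$. If $\mathbb EU(Y_t)>Kn/2$, then $\mathbb E|\nabla U|^2\ge2\mathbb EU>\mathbb E\Delta U$, so this derivative is negative. Thus $\mathbb EU(Y_t)\le Cn$ for all $t$. Since $|\nabla U|^2\le2KU$, the point $m_t$ stays in a compact set depending only on $K$. Hence $\theta(m_t)\ge c_0$.

Write $D_t=W_2(\nu_t,\pi)$. Synchronous coupling with a stationary Langevin diffusion gives
$$D_t\le D_s+C\sqrt n\int_s^t|m_u-m_*|\,du .$$
The first component of $m_t-m_*$ is $O(D_t/\sqrt n)$. For the second, apply Lemma 3(c) and (e) with $\vartheta\equiv1$. Together these give, for $0<t-s\le2$,
$$|m_t-m_*|\le\frac{CD_s}{\sqrt{n(t-s)}}+C\int_s^t\frac{|m_u-m_*|}{\sqrt{t-u}}\,du .$$
By Lemma 2,
$$|m_t-m_*|\le\frac{CD_s}{\sqrt{n(t-s)}},\qquad D_t\le CD_s\qquad(0<t-s\le2). \tag{3.1}$$

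Couple $Y^*\sim\pi$ optimally with $Y_{s+1}$, and put $v=Y^*-Y_{s+1}$. On $[s+1,s+2]$, the process $Y_u+(s+2-u)v$ starts with law $\pi$ and ends at $Y_{s+2}$. Its drift differs from the Langevin drift by at most $C|v|+|\theta(m_u)-1|\,|\nabla U(Y_u)|$. Girsanov's theorem and (3.1) give
$$H(\nu_{s+2}|\pi)\le CD_s^2 . \tag{3.2}$$

Next we use the entropy argument of [10]. By Lemma 3(b), the relative Fisher information $\mathcal I_t$ of $\nu_t$ is locally bounded for $t>0$. This justifies the chain rule for entropy [1, Chapter 10]. Write $m_t=(q,r)$ and
$$S=\int\nabla U\cdot\nabla\log\frac{d\nu_t}{d\pi}\,d\nu_t=\frac{q-r}h .$$
Cauchy–Schwarz gives $S^2\le q\,\mathcal I_t/h$, and Lemma 1 gives $(\theta-1)q=(1-\rho)(r-q)$. Hence
$$\frac d{dt}H(\nu_t|\pi)=-\mathcal I_t-(\theta-1)S=-\mathcal I_t+(1-\rho)\frac{hS^2}q\le-(1\wedge\rho)\,\mathcal I_t\le-cH(\nu_t|\pi).$$
Together with (3.1), (3.2) and Talagrand's inequality, this proves (R). Since $D_0\le C\sqrt n$, the bound on $m_t-m_*$ follows from (R) and (3.1). ∎

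## 4. One accepted move

For $y\in\mathbb R^n$, put
$$g=\sigma\nabla U(y),\qquad W_y(z)=U(y+\sigma z)-U(y),\qquad w_y=1\wedge e^{-W_y},$$
$$q(y)=|g|^2/2,\qquad r(y)=\gamma(W_y),\qquad a(y)=\gamma(w_y).$$
The chain of accepted moves is $X_{j+1}=X_j+\sigma\xi_{j+1}$. Given $X_j=y$, the vector $\xi_{j+1}$ has density $w_y/a(y)$ with respect to $\gamma$. Its kernel $\tilde P$ preserves the measure $a\pi$. We recover RWM by holding at each $X_j$ for conditionally independent geometric times of mean $1/a(X_j)$.

The next two formulas hold for every $\ell>0$. The heat equation gives $r=n^{-1}{\rm div}F_\sigma$, where
$$F_\sigma(y)=n\int_0^h\mathbb E\nabla U(y+\sqrt{2u}\,Z)\,du,\qquad{\rm Lip}\,F_\sigma\le K\ell^2,\qquad|F_\sigma-nh\nabla U|\le K\ell^3. \tag{4.1}$$
Since $|\nabla W_y(z)-g|\le K\sigma^2|z|$, the Gaussian Poincaré inequality gives
$$W_y(z)=g\cdot z+r(y)+R_y(z),\qquad\|R_y\|_{L^2(\gamma)}\le K\ell^2/\sqrt n . \tag{4.2}$$

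Thus $r$ is a normalized divergence. Directly from its definition, $r\in[\ell^2/2,K\ell^2/2]$ and ${\rm Lip}\,r\le K\ell$. The event $\{g\cdot Z\le0,\ |Z|^2\le2n\}$ has probability at least $1/4$, so $a\ge e^{-K\ell^2}/4\ge c$ everywhere. In particular, Lipschitz functions of $\xi_{j+1}$ are conditionally sub-Gaussian, with dimension-free constants.

From now on, $Y$ solves (2.2) with $Y_0=X_0=x$ and $c_0\le\vartheta\le2$. Then $\mathbb E|Y_t|^2\le Cn$. Let $\bar\vartheta_j$ be the average of $\vartheta$ on $[t_j,t_{j+1}]$, and put $\sigma Z_{j+1}=\sqrt2(B_{t_{j+1}}-B_{t_j})$. Given $Y_{t_j}=y$, the usual Euler estimate is
$$Y_{t_{j+1}}=y-h\bar\vartheta_j\nabla U(y)+\sigma Z_{j+1}+\eta,\qquad\|\eta\|_{L^2}\le Ch(1+h|y|). \tag{4.3}$$
The same error bound holds on shorter intervals.

**Lemma 5.** *There is $K_1=K_1(K)$ such that the ball $\mathcal B=\{|y|\le K_1\sqrt n\}$ has probability at least $1-e^{-n}$ under $\pi$, under the law of each $Y_t$, and under the law of each $X_j$ with $j\le J$.*

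*Proof.* For $\pi$ and $Y_t$, use concentration. For $X_j$, (4.2) gives
$$e^{-U(y)/2}\,\tilde Pe^{U/2}(y)=\gamma(e^{-|W_y|/2})/a(y)\le C\min\{1,\ |g|^{-1}+n^{-1/2}\}.$$
This is at most $1$ unless $|g|\le C$, in which case $U(y)\le Cn$. Hence $\tilde Pe^{U/2}\le e^{U/2}+e^{Cn}$, and $\mathbb Ee^{U(X_j)/2}\le(j+1)e^{Cn}$. Apply Markov's inequality and $U(y)\ge|y|^2/2$. ∎

Let $q_0=\max_{\mathcal B}q\le C$. The function $q\wedge q_0$ is $Cn^{-1/2}$-Lipschitz. Define
$$p(y)=(q(y)\wedge q_0,\ r(y)),\qquad\bar p_j=\mathbb E\,p(Y_{t_j}),\qquad\Delta_j=|p(X_j)-\bar p_j| .$$

**Lemma 6.** *Let $y\in\mathcal B$, and let $\xi$ have law $w_y\gamma/a(y)$. Evaluate $\alpha,\theta,\psi$ at $p(y)$. Then*
$$|a(y)-\alpha|+|\mathbb E\xi+\theta g/2|+|\mathbb EW_y(\xi)-\psi|\le Cn^{-1/2}.$$
*Also $\mathbb EW_y(\xi)^2\le C$ and $W_2({\rm Law}(\xi),\gamma)\le C$. If $f$ and $\nabla f$ are Lipschitz, then*
$$\big|\tilde Pf(y)-\mathbb Ef(y-h\theta\nabla U(y)+\sigma Z)\big|\le Ch\,({\rm Lip}f+{\rm Lip}\nabla f). \tag{4.4}$$

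*Proof.* Let $\xi^\circ$ be as in Lemma 1, with $r=r(y)$. By (4.2), $|a(y)-\alpha|\le Cn^{-1/2}$, and the densities of $\xi$ and $\xi^\circ$ differ by $O(n^{-1/2})$ in $L^2(\gamma)$. Thus, for any $G\in L^2(\gamma)$,
$$|\mathbb EG(\xi)-\mathbb EG(\xi^\circ)|\le Cn^{-1/2}\,{\rm Var}_\gamma(G)^{1/2}. \tag{4.5}$$
Taking $G$ linear gives the estimate for $\mathbb E\xi$. The two estimates for $W_y(\xi)$ then follow from (4.2) and $w_y/a\le C$. Talagrand's inequality gives $W_2^2\le2\log(1/a(y))$.

For (4.4), use (4.5) to replace $\xi$ by $\xi^\circ$, at cost $Ch\,{\rm Lip}f$. Each of $\xi^\circ$ and $Z-\theta g/2$ is the sum of a standard Gaussian vector in $g^\perp$ and an independent vector parallel to $g$. In both cases the parallel part has mean $-\theta g/2$ and bounded variance. Taylor expansion of the parallel part around its mean bounds the remaining difference by $C\sigma^2{\rm Lip}\nabla f$. ∎

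Define $m_t$ from $Y$ as in (1.1).

**Lemma 7.** *For $t\in[t_j,t_{j+1}]$, we have $|m_t-\bar p_j|\le C\omega_j$.*

*Proof.* The case $j=0$ follows from boundedness. Let $j\ge1$. The first components differ by $O(n^{-1/2})$, by Lemma 5 and $\|Y_t-Y_{t_j}\|_{L^2}\le C$. By (4.1) and Lemma 3(b),
$$|h\,\mathbb E\Delta U(Y_t)-\mathbb E\,r(Y_t)|\le C\omega_j .$$
By (4.3), $\mathbb E\,r(Y_t)=\mathbb E\,r(T(Y_{t_j}))+O(h)$, where $T(y)=y-b\nabla U(y)+z$. Here $0\le b\le2h$, and $z=\sqrt2(B_t-B_{t_j})$ is independent of $Y_{t_j}$. For fixed $z$, the chain rule gives
$$r\circ T-r=n^{-1}{\rm div}(F_\sigma\circ T-F_\sigma)+O(h).$$
Apply Lemma 3(b) and $\|T(Y_{t_j})-Y_{t_j}\|_{L^2}\le C$. ∎

## 5. The coupling

To treat Theorems 1 and 2 together, we assume only that $Y$ solves (1.1) approximately. Precisely, we assume that for $j\le J$ and $t\in[t_j,t_{j+1}]$,
$$|\vartheta_t-\theta(\bar p_j)|\le CL\omega_j,\qquad|\bar p_j-m_*|\le C(e^{-cj/n}+L\omega_j). \tag{H}$$
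By Lemmas 4 and 7, the solution of (1.1) satisfies (H).

Let $(\mathcal F_j)$ be any filtration with respect to which $X$ is Markov with kernel $\tilde P$.

**Lemma 8.** *Assume (H), and let $i\le k\le J$. Let $f$ be either $q\wedge q_0$ or $r(\cdot+v)$, where $v$ is $\mathcal F_i$-measurable. With overwhelming probability,*
$$|f(X_k)-Q_{t_i,t_k}f(X_i)|\le\frac{CL^3}{\sqrt n}+\frac C{\sqrt n}\sum_{j=i}^{k-1}\omega_{k-j}\Delta_j .$$

*Proof.* Condition on $\mathcal F_i$ and put $f_j=Q_{t_j,t_k}f$. Lemma 3 gives
$${\rm Lip}f_j\le C\omega_{k-j}\quad(j\le k),\qquad{\rm Lip}\nabla f_j\le C\sqrt n\,\omega_{k-j}^2\quad(j<k). \tag{5.1}$$
For the second bound, split $[t_j,t_k]$ in half. Now write
$$f(X_k)-f_i(X_i)=\sum_{j=i}^{k-1}\big[f_{j+1}(X_{j+1})-\tilde Pf_{j+1}(X_j)\big]+\sum_{j=i}^{k-1}(\tilde P-Q_{t_j,t_{j+1}})f_{j+1}(X_j).$$
The first sum is a martingale with sub-Gaussian increments and total variance proxy at most $C\sigma^2\sum_{j\le J}\omega_j^2\le CL^2/n$. With overwhelming probability, its absolute value is at most $L^2/\sqrt n$.

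By Lemma 5 we may assume that all $X_j$ lie in $\mathcal B$. In the second sum, the term $j=k-1$ is $O(n^{-1/2})$, by (4.3) and the $W_2$ bound of Lemma 6. By (4.3), (4.4) and (5.1), each other term has absolute value at most
$$Ch\sqrt n\,\omega_{k-j}^2+Ch\sqrt n\,\omega_{k-j}\,|\theta(p(X_j))-\bar\vartheta_j| .$$
By (H), the last factor is at most $C(\Delta_j+L\omega_j)$. Sum over $j$, using $\sum_j\omega_{k-j}\omega_j\le CL^2$. ∎

The next proposition implies Theorem 3.

**Proposition 9.** *Assume (H). There is a coupling of $X$ and $Y$ such that, with probability at least $1-C/L$, for all $j\le J$,*
$$X_j\in\mathcal B,\qquad|X_j-Y_{t_j}|\le L^4,\qquad\Delta_j\le CL^4\omega_j .$$

*Proof.* At step $j$, given the past, draw $(\xi_{j+1},Z_{j+1})$ from a measurably chosen $W_2$-optimal coupling. Fill in $B$ on $[t_j,t_{j+1}]$ with an independent Brownian bridge. Both processes then have the correct laws. Let $\mathcal F_j$ be the joint past, and put $V_j=X_j-Y_{t_j}$ and $D=L^4$.

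**Step 1: $V$ controls $\Delta$.** Let $f$ be a component of $p$. By (5.1) and concentration of $Y_{t_i}$, with overwhelming probability,
$$|Q_{t_i,t_k}f(X_i)-\mathbb Ef(Y_{t_k})|\le C\omega_{k-i}(|V_i|+L).$$
Combine this with Lemmas 8 and 2. On an overwhelming event $\Omega$,
$$\Delta_k\le C\omega_{k-i}\,(|V_i|+L^3)\,e^{C(k-i)/n}\qquad\text{for all }0\le i\le k\le J. \tag{5.2}$$
We may also require that on $\Omega$, for all $j\le J$,
$$X_j,\,Y_{t_j}\in\mathcal B,\qquad|U(Y_{t_j})-\mathbb EU(Y_{t_j})|\le L\sqrt n . \tag{5.3}$$
The last bound follows from concentration of the $C$-Lipschitz function $\sqrt U$.

**Step 2: the Lyapunov function.** Set
$$\beta=\frac{\partial_r\theta(m_*)}{\partial_r\psi(m_*)}\in[0,C],\qquad\chi=\theta-\beta\psi .$$
Both $\theta$ and $\psi$ are constant on the diagonal $q=r$, which contains $m_*$. Also $\partial_r\chi(m_*)=0$. Therefore $\nabla\chi(m_*)=0$, and
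$$|\chi(p(X_j))-\chi(\bar p_j)|\le C\Delta_j\,(\Delta_j+|\bar p_j-m_*|). \tag{5.4}$$
Define
$$e_j=U(X_j)-\mathbb EU(Y_{t_j}),\qquad\mathcal E_j=|V_j|^2+\beta h\,e_j^2 ,$$
so that $\mathcal E_0=0$. Let $N$ be the first $j\le J$ at which (5.3) fails or $|V_j|>D$. Put $N=J$ if there is no such $j$. For $j<N$, Taylor's formula gives
$$|e_j|\le C\sqrt n\,(|V_j|+L),\qquad V_j\cdot\nabla U(X_j)=e_j+O(L\sqrt n). \tag{5.5}$$

**Step 3: the drift.** Fix $j<N$. Write $\delta V=V_{j+1}-V_j$, $\delta e=e_{j+1}-e_j$ and $\mathbb E_j=\mathbb E[\,\cdot\,|\mathcal F_j]$. By Itô's formula, the increment of $\mathbb EU(Y_t)$ over $[t_j,t_{j+1}]$ is $O(1)$. By Lemma 7 and (H), it equals $\psi(\bar p_j)+O(L\omega_j)$. Lemma 6, (4.3) and (H) now give
$$\begin{aligned}\mathbb E_j\delta V&=-h\theta(\bar p_j)\big(\nabla U(X_j)-\nabla U(Y_{t_j})\big)-h\big(\theta(p(X_j))-\theta(\bar p_j)\big)\nabla U(X_j)+O(h\sqrt nL\omega_j),\\ \mathbb E_j\delta e&=\psi(p(X_j))-\psi(\bar p_j)+O(L\omega_j),\end{aligned}$$
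together with $\mathbb E_j|\delta V|^2\le Ch$ and $\mathbb E_j(\delta e)^2\le C$.

Split $\mathcal E_{j+1}-\mathcal E_j=\zeta_j+\zeta'_j$, where
$$\zeta_j=2V_j\cdot\delta V+2\beta h\,e_j\,\delta e,\qquad\zeta'_j=|\delta V|^2+\beta h(\delta e)^2 .$$
By strong convexity and (5.5),
$$\mathbb E_j\zeta_j\le-ch|V_j|^2-2h\,e_j\big(\chi(p(X_j))-\chi(\bar p_j)\big)+Ch\sqrt nL\,(\Delta_j+D\omega_j).$$
The two feedback terms have combined into a difference of values of $\chi$. Using (5.4) and $\mathcal E_j\le C(|V_j|^2+L^2)$, we obtain
$$\mathbb E_j\zeta_j\le-ch\,\mathcal E_j+Ch\,E_j,\qquad E_j=\sqrt n\,\Delta_j\big[D(\Delta_j+|\bar p_j-m_*|)+L\big]+\sqrt n\,\omega_jLD . \tag{5.6}$$

**Step 4: closing the estimate.** Let $M_k=\sum_{j<k\wedge N}(\zeta_j-\mathbb E_j\zeta_j)$. For $j<N$ we have $\mathbb E_j\zeta_j^2\le ChD^2$ and $\mathbb E_j\zeta'_j\le Ch$. Also $hJ\le CL^2$. By the inequalities of Doob and Markov, with probability at least $1-C/L$,
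$$\max_k|M_k|\le DL^2,\qquad\sum_{j<N}\zeta'_j\le L^3 .$$
Work on the intersection of this event with $\Omega$. Let $A\ge1$ be a constant to be chosen.

For $j\le An$, (5.2) with $i=0$ gives $E_j\le C_AL^3D\sqrt n\,\omega_j$. The sum of $hE_j$ over these indices is at most $C_AL^3D$.

For $An<j<N$, (5.2) with $i=j-n$ gives $\sqrt n\,\Delta_j\le CD$. By (H), $E_j\le Ce^{-cA}D^2+CLD$, with $C$ independent of $A$.

Iterate (5.6), and use summation by parts on the martingale terms. This yields
$$\mathcal E_N\le Ch\sum_{j<N}(1-ch)^{N-1-j}E_j+2\max_k|M_k|+L^3\le Ce^{-cA}D^2+C_AL^3D .$$
Choose $A$ so that $Ce^{-cA}\le1/2$. For large $n$ we get $|V_N|^2\le\mathcal E_N<D^2$. Since (5.3) holds on $\Omega$, it follows that $N=J$ and $|V_j|\le D$ for all $j\le J$. The bound on $\Delta_j$ follows from (5.2) with $i=(j-n)_+$. ∎

## 6. From the coupling to total variation

The lower bound uses a version of Marton's transport argument. See [15] for related arguments applied to cutoff.

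**Lemma 10.** *Suppose $\nu$ satisfies an LSI with constant $C$, and $W_2(\nu,\pi)\ge R\ge L^2$. Then there is a $1$-Lipschitz $f$ with $\pi(f>0)+\nu(f<R/4)\le e^{-cL^2}$.*

*Proof.* Condition a $W_1$-optimal coupling on the event that the two points are within $2W_1(\nu,\pi)$ of each other. This event has probability at least $1/2$. The conditioned marginals have relative entropy at most $\log2$ with respect to $\nu$ and $\pi$. Talagrand's inequality therefore gives $W_2(\nu,\pi)\le2W_1(\nu,\pi)+C$.

By duality, there is a $1$-Lipschitz $f$ with $\pi(f)=-L$ and $\nu(f)\ge(R-C)/2-L$. Apply concentration. ∎

**Proposition 11.** *Suppose $Y$ satisfies (H) and its laws $\nu_t$ satisfy (R). Let $\tau=\inf\{t:W_2(\nu_t,\pi)\le1\}$. Then (1.2) holds with $k_*=\tau/(h\alpha_*)$.*

*Proof.* Each coordinate has variance at least $1/K$ under $\pi$, by the Cramér–Rao inequality. Thus $\sqrt{n/K}\le W_2(\nu_0,\pi)\le C\sqrt n$. It follows that $W_2(\nu_\tau,\pi)=1$ and, by (R), that $\tau\le CL$. We use the coupling of Proposition 9.

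**The clock.** Let $S_j$ be the time of the $j$th acceptance. On the event of Proposition 9, Lemma 6 and (H) give
$$|a(X_j)^{-1}-\alpha_*^{-1}|\le C(e^{-cj/n}+L^4\omega_j).$$
These bounds sum to $O(n)$ over $j\le J$. The holding times are conditionally independent with bounded variances. By Kolmogorov's inequality, with probability at least $1-C/L$,
$$|S_j-j/\alpha_*|\le Cn\qquad\text{for all }j\le J. \tag{6.1}$$

**Lower bound.** By (R), there is $C_1$ such that $W_2(\nu_{t_j},\pi)\ge L^5$ whenever $t_j\le\tau-C_1\log L$. For each such $j$, take $f_j$ from Lemma 10. Let $\mathcal A$ be the set where all these functions are nonpositive. Then $\pi(\mathcal A)\ge1-e^{-cL^2}$.

With probability at least $1-C/L$, all these $j$ satisfy $f_j(X_j)\ge L^5/4-L^4>0$, so $X_j\notin\mathcal A$. By (6.1), at any time $k\le k_*-Cn\log L$ the algorithm is at one of these points $X_j$. This proves the first line of (1.2).

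**Upper bound.** We first show that $n$ further accepted moves turn a Wasserstein bound into a density bound. We use a shifted path, a device familiar from Harnack inequalities [3].

Let $i=\lceil\tau/h\rceil$. By (R), $W_2(\nu_{t_i},\pi)\le C$. Using independent randomness, couple $X^*\sim\pi$ optimally with $Y_{t_i}$, and add $X^*$ to the filtration from time $i$ on. Put $v=X^*-X_i$. Then $|v|\le2L^4$ with probability at least $1-C/L$. For $i\le j\le i+n$, define
$$v_j=\Big(1-\frac{j-i}n\Big)v,\qquad\hat X_j=X_j+v_j,\qquad b=\frac v{\sigma n}.$$
Thus $\hat X_i=X^*$, $\hat X_{i+n}=X_{i+n}$, and $\hat X_{j+1}-\hat X_j=\sigma(\xi_{j+1}-b)$.

Lemma 3(b) and (4.1) give $|Q_{t_i,t_j}(r(\cdot+v_j)-r)|\le C\omega_{j-i}|v|$. For $j=i$ this follows instead from ${\rm Lip}\,r\le C$. Apply Lemma 8 to both $r$ and $r(\cdot+v_j)$, and insert the bound on $\Delta$ from Proposition 9. With probability at least $1-C/L$, all $j\in[i,i+n)$ satisfy
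$$|v|\le2L^4,\qquad X_j\in\mathcal B,\qquad|r(\hat X_j)-r(X_j)|\le CL^6\omega_{j-i}. \tag{6.2}$$

Let $\kappa_y$ be the Lebesgue density of $w_y\gamma/a(y)$. Suppose (6.2) holds at $j$, and write $y=X_j$ and $\hat y=\hat X_j$. Then $\kappa_{\hat y}(z-b)$ is proportional to $\kappa_y(z)e^{-G(z)}$, where
$$G(z)=-b\cdot z+W_{\hat y}(z-b)_+-W_y(z)_+ .$$
We have $|W_{\hat y}(z-b)-W_{\hat y}(z)|\le C|b|(1+\sigma^2|z|)$. The function $W_{\hat y}-W_y$ is $K\sigma|v|$-Lipschitz, with Gaussian mean $r(\hat y)-r(y)$. Hence $|G|$ is at most $|r(\hat y)-r(y)|$ plus a variable whose sub-Gaussian norm under $\gamma$ is $O(L^4/\sqrt n)$. Since $r$ and $w_y/a(y)$ are bounded,
$$\begin{aligned}H\big(\kappa_y\,|\,\kappa_{\hat y}(\cdot-b)\big)&=\kappa_y(G)+\log\kappa_y(e^{-G})\le\kappa_y(G+e^{-G}-1)\\&\le C\gamma(G^2e^{|G|})\le CL^{12}\omega_{j-i}^2 .\end{aligned}$$

Let $\mathbf 1_j$ be the indicator of (6.2) at $j$, which is $\mathcal F_j$-measurable. Put
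$$\Lambda=\sum_{j=i}^{i+n-1}\mathbf 1_j\log\frac{\kappa_{X_j}(\xi_{j+1})}{\kappa_{\hat X_j}(\xi_{j+1}-b)} .$$
Then $\mathbb E\Lambda\le CL^{13}$ and $\mathbb Ee^{-\Lambda}=1$, so $\mathbb E\Lambda_+\le CL^{13}$. Let $\mathcal G$ be the event that all the indicators equal $1$ and $\Lambda\le L^{14}$. It has probability at least $1-C/L$.

Given $\mathcal F_i$, the event $\mathcal G$ is determined by the path $\hat X$. On $\mathcal G$, the density of this path with respect to the $\tilde P$-chain started at $X^*$ is $e^\Lambda$. Since $a\pi$ is invariant for $\tilde P$ and $c\le a\le1$, we conclude that
$$\mathbb P(\mathcal G,\ X_{i+n}\in\cdot\,)\le e^{L^{14}}\,\pi\tilde P^n\le Ce^{L^{14}}\pi . \tag{6.3}$$

We finish with a mixing bound that is doubly logarithmic in the density, as in [12]. For each integer $s\le k_*+Cn$, let
$$\mu_s=\mathbb P(\mathcal G,\ S_{i+n}=s,\ X_{i+n}\in\cdot\,).$$
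By (6.1), these measures have total mass at least $1-C/L$. Discard those of mass less than $n^{-3}$, which loses at most $1/n$. By (6.3), each remaining measure, once normalized, has density at most $e^{2L^{14}}$ with respect to $\pi$. By (1.3), it is within $1/L$ of $\pi$ after $Cn\log L$ steps.

For $k\ge k_*+Cn$, the strong Markov property at $S_{i+n}$ gives $\delta_xP^k\ge\sum_s\mu_sP^{k-s}$. The second line of (1.2) follows. ∎

**Proof of Theorem 1.** The solution of (1.1) satisfies (H) and (R). Proposition 11 gives (1.2) and $k_*\le Cn\log n$. For the lower bound on $\sup_xk_*(x)$, compare (1.2) with Theorem 2(a), proved next, and use $\pi(|x|\le2\sqrt n)\ge3/4$. ∎

## 7. Proof of Theorem 2

**The Langevin time.** Put $u_t(x)=W_2(\mu^x_t,\pi)$. By synchronous coupling, $u_t$ is $e^{-t}$-Lipschitz and $u_{t+s}\le e^{-s}u_t$. Since $1<\pi(u_0)\le\sqrt{2n}$, we have $T_\pi\le CL$ and $\pi(u_{T_\pi})=1$.

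Let $Q_t$ be the Langevin semigroup. Each coordinate function has Dirichlet energy $1$ and variance at least $1/K$. Jensen's inequality for its spectral measure gives
$$\pi(u_t^2)\ge\sum_i{\rm Var}_\pi(Q_tx_i)\ge\frac nKe^{-2Kt}.$$
The Poincaré inequality gives $1\le\pi(u_{T_\pi}^2)\le2$. Hence $T_\pi\ge cL$. By concentration, outside a set of $\pi$-measure $e^{-n^c}$,
$$|x|\le2\sqrt n,\qquad\tfrac12\le u_{T_\pi}(x)\le2 . \tag{7.1}$$

**A stationary estimate.** Suppose only that $\ell\le L$. Write
$$r-q=n^{-1}({\rm div}F_\sigma-F_\sigma\cdot\nabla U)+n^{-1}(F_\sigma-nh\nabla U)\cdot\nabla U .$$
Integration by parts gives
$$\pi\big[({\rm div}F-F\cdot\nabla U)^2\big]=\pi\big[{\rm tr}((DF)^2)+F\cdot\nabla^2U\,F\big].$$
Together with (4.1), this yields
$$\|r-q\|_{L^2(\pi)}\le C(\ell^2+\ell^3)/\sqrt n . \tag{7.2}$$

**Part (a).** Take $\vartheta\equiv1$, so that (R) holds. By (5.1), $\bar p_j=Q_{t_j}p(x)$ is a $C\omega_j$-Lipschitz function of $x$. Its $\pi$-mean is $\pi(p)=m_*+O(n^{-1/2})$, by (7.2) and Lemma 5. Thus, with overwhelming $\pi$-probability, $|\bar p_j-m_*|\le CL\omega_j$ for all $j\le J$. Since $\theta(m_*)=1$, this implies (H).

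Under (7.1), the time $\tau$ of Proposition 11 is within $\log2$ of $T_\pi$. That proposition proves (a).

**Part (b): the acceptance rate.** Strong convexity gives, for the density of $\pi$,
$$\pi(y)\wedge\pi(y+z)\le\sqrt{\pi(y)\pi(y+z)}\le\pi(y+z/2)\,e^{-|z|^2/8}.$$
Therefore, for every $\ell$,
$$\pi(a)\le(1+\ell^2/4n)^{-n/2}. \tag{7.3}$$
For $\ell\le L$, put $w_y^0(z)=1\wedge e^{-g\cdot z-q(y)}$ and $\epsilon(y)=\|w_y-w^0_y\|_{L^2(\gamma)}$. By (4.2), (7.2) and Lemma 1,
$$\|\epsilon\|_{L^2(\pi)}\le\frac{CL^3}{\sqrt n},\qquad\gamma(w_y^0)=2\Phi(-|g|/2),\qquad\mathbb E[(Z+g/2)\,w^0_y(Z)]=0. \tag{7.4}$$
Also ${\rm Var}_\pi|\nabla U|\le K^2$. Hence $\pi(a)=2\Phi(-\sigma\sqrt I/2)+o(1)$. For $\ell>L$, both sides tend to zero.

**Part (b): the mixing time.** For $0<s<\infty$, enlarge $K$ if necessary and apply (a).

It remains to treat $\ell\to0$ and $\ell\to\infty$. Fix $A>0$ and let $k=\lfloor AnL\rfloor$. Since $IT_\pi\le CnL$, it suffices to prove that $\int d_x(k)\,\pi(dx)\to1$.

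Start RWM from $x\sim\pi$, and let $N_k$ be the number of acceptances by time $k$. Then $\mathbb EN_k=k\pi(a)$. If $\ell>L$, this tends to zero by (7.3). The chain then stays at $x$ with probability tending to one, and we are done. So assume $\ell\le L$. By (7.3), $\ell^2\pi(a)\to0$. Hence
$$\mathbb P(hN_k\le T_\pi/2)\to1. \tag{7.5}$$

Couple the accepted moves with a Langevin diffusion $Y$ started at $x$, using the construction in Proposition 9. After $j$ steps of RWM, write $y=X_{N_j}$, $y'=Y_{hN_j}$ and $V=y-y'$. Stop when $|y|$ or $|y'|$ exceeds $2\sqrt n$. RWM and $Y$ are each stationary, so stopping occurs by time $k$ with probability at most $2(k+1)e^{-cn}$.

Before stopping, $|g|\le CL$, and the Euler error in (4.3) is $O(Lh)$. By (7.4), the conditional mean of the next increment of $V$ is
$$\sigma\,\mathbb E[Zw_y(Z)]+a(y)h\nabla U(y')+O(Lh)=-a(y)h\big(\nabla U(y)-\nabla U(y')\big)+O\big(\sigma L\epsilon(y)+Lh\big).$$
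By Talagrand's inequality, its conditional second moment is at most
$$C\sigma^2a(y)\log(1/a(y))+Ch^2n\le CL^4/n .$$
Let $z_j$ be the mean square of the stopped difference after $j$ steps. Convexity, stationarity of RWM and (7.4) give
$$z_{j+1}\le z_j+CL^5(1+\sqrt{z_j})/n .$$
Since $k\le nL^2$, it follows that $z_k\le CL^{14}$. Thus
$$\mathbb P\big(|X_{N_k}-Y_{hN_k}|\le L^8\big)\to1. \tag{7.6}$$

For $x$ satisfying (7.1) and $t\le T_\pi/2$, we have $u_t(x)\ge\frac12e^{T_\pi/2}\ge n^c$. Apply Lemma 10 to $\mu^x_{jh}$ for each $j\le k$ with $jh\le T_\pi/2$. The set $\mathcal A_x$ on which all the resulting functions are nonpositive has $\pi$-measure $1-o(1)$. By (7.5) and (7.6), RWM lies in $\mathcal A_x$ at time $k$ with probability $o(1)$, on average over $x$. Hence $\int d_x(k)\,\pi(dx)\to1$. ∎

## 8. Proof of the corollary

**(a)** Here constants may depend on $V$. The negative of the one-dimensional generator is unitarily equivalent to a Schrödinger operator with potential $V'^2/4-V''/2\ge y^2/4-K/2$. Its eigenvalues $0<\lambda_1<\lambda_2<\cdots$ therefore grow at least linearly. Tensorization of $W_2^2$ and the bound $W_2^2\le2H\le2\chi^2$ give, for $t\ge1$,
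$$\pi(u_t^2)\le2n\sum_{j\ge1}e^{-2\lambda_jt}\le Cne^{-2\lambda_1t}.$$
The eigenfunction for $\lambda_1$ has mean zero and changes sign exactly once, so it is not orthogonal to the identity function. Hence
$$\pi(u_t^2)\ge\sum_i{\rm Var}_\pi(Q_tx_i)\ge cne^{-2\lambda_1t}.$$
Since $1\le\pi(u_{T_\pi}^2)\le2$, we get $T_\pi=\log n/(2\lambda_1)+O(1)$. Apply Theorem 2(a).

**(b)** The solution of (1.1) has law $N(b_t,v_t\,{\rm Id})$. Put $z_t=v_t+|b_t|^2/n$. Then $m_t=(\ell^2z_t/2,\ \ell^2/2)$, and
$$\dot b_t=-\theta(m_t)\,b_t,\qquad\dot z_t=2\rho(m_t)(1-z_t).$$
Differentiating (2.1) gives $\rho(m_*)=1-\frac{\ell^2}2\partial_r\theta(m_*)=\rho_\ell$. Because $v_t$ and $|b_t|/\sqrt n$ are bounded,
$$W_2(\nu_t,\pi)=\big(|b_t|^2+n(\sqrt{v_t}-1)^2\big)^{1/2}\asymp|b_t|+\sqrt n\,|z_t-1| .$$
Since $|m_t-m_*|\le Ce^{-ct}$, it follows that
$$W_2(\nu_t,\pi)\asymp|x|\,e^{-t}+\frac{\big||x|^2-n\big|}{\sqrt n}\,e^{-2\rho_\ell t}.$$
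Thus $\sup_x\tau(x)=\log n/(2\min(1,2\rho_\ell))+O(1)$, and Theorem 1 gives the formula.

For a standard normal variable $\zeta$, we have $\rho_\ell=\mathbb E[(\zeta-\ell/2)^2\mid\zeta>\ell/2]$. The overshoot $\zeta-\ell/2$ has conditional density proportional to $e^{-y^2/2-\ell y/2}$ on $(0,\infty)$. So $\rho_\ell$ decreases strictly from $1$ to $0$. Direct differentiation gives
$$\frac d{d\ell}\big[\ell^2\Phi(-\ell/2)\rho_\ell\big]=4\ell\,\Phi(-\ell/2)\big(\rho_\ell-\tfrac12\big).$$
Hence $2\ell^2\Phi(-\ell/2)\rho_\ell$ has its unique maximum where $\rho_\ell=1/2$. This function dominates $\ell^2\Phi(-\ell/2)\min(1,2\rho_\ell)$ and equals it at that point, so the latter has the same unique maximizer. Numerically, $\ell\approx1.85$ and $2\Phi(-\ell/2)\approx0.355$. ∎

The product $\ell^2\alpha\rho$ is the entropy-dissipation coefficient that Jourdain, Lelièvre and Miasojedow [10] proposed to maximize for their limiting equation. Part (b) shows that, for the standard Gaussian, maximizing its equilibrium value also minimizes the worst-case mixing time of the algorithm itself to leading order.

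## References

1. L. Ambrosio, N. Gigli, G. Savaré. *Gradient Flows in Metric Spaces and in the Space of Probability Measures*, 2nd ed. Birkhäuser, 2008.
2. C. Andrieu, A. Lee, S. Power, A. Q. Wang. Explicit convergence bounds for Metropolis Markov chains: isoperimetry, spectral gaps and profiles. *Ann. Appl. Probab.* 34 (2024). arXiv:2211.08959.
3. M. Arnaudon, A. Thalmaier, F.-Y. Wang. Harnack inequality and heat kernel estimates on manifolds with curvature unbounded below. *Bull. Sci. Math.* 130 (2006).
4. D. Bakry, I. Gentil, M. Ledoux. *Analysis and Geometry of Markov Diffusion Operators*. Springer, 2014.
5. A. Brown. Convergence of independence Metropolis–Hastings algorithms in high dimensions: iteration lengths, cutoff profiles, and diagnostic unreliability. arXiv:2610.34531.
6. Y. Chen, R. Dwivedi, M. J. Wainwright, B. Yu. Fast mixing of Metropolized Hamiltonian Monte Carlo: benefits of multi-step gradients. *J. Mach. Learn. Res.* 21 (2020).
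7. O. F. Christensen, G. O. Roberts, J. S. Rosenthal. Scaling limits for the transient phase of local Metropolis–Hastings algorithms. *J. R. Stat. Soc. B* 67 (2005).
8. R. Dwivedi, Y. Chen, M. J. Wainwright, B. Yu. Log-concave sampling: Metropolis–Hastings algorithms are fast. *J. Mach. Learn. Res.* 20 (2019).
9. B. Jourdain, T. Lelièvre, B. Miasojedow. Optimal scaling for the transient phase of the random walk Metropolis algorithm: the mean-field limit. *Ann. Appl. Probab.* 25 (2015), 2263–2300.
10. B. Jourdain, T. Lelièvre, B. Miasojedow. Optimal scaling for the transient phase of Metropolis Hastings algorithms: the longtime behavior. *Bernoulli* 20 (2014), 1930–1978.
11. J. Kuntz, M. Ottobre, A. M. Stuart. Diffusion limit for the random walk Metropolis algorithm out of stationarity. *Ann. Inst. H. Poincaré Probab. Statist.* 55 (2019).
12. E. Lubetzky, A. Sly. Cutoff for the Ising model on the lattice. *Invent. Math.* 191 (2013).
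13. J. C. Mattingly, N. S. Pillai, A. M. Stuart. Diffusion limits of the random walk Metropolis algorithm in high dimensions. *Ann. Appl. Probab.* 22 (2012).
14. F. Pedrotti. Entropy-Wasserstein regularization, defective local concentration and a cutoff criterion beyond non-negative curvature. arXiv:2601.13259.
15. F. Pedrotti, J. Salez. A transport approach to the cutoff phenomenon. arXiv:2509.08560.
16. F. Pedrotti, J. Salez. The local product condition implies cutoff. arXiv:2607.05345.
17. G. O. Roberts, A. Gelman, W. R. Gilks. Weak convergence and optimal scaling of random walk Metropolis algorithms. *Ann. Appl. Probab.* 7 (1997), 110–120.
18. G. O. Roberts, J. S. Rosenthal. Complexity bounds for Markov chain Monte Carlo algorithms via diffusion limits. *J. Appl. Probab.* 53 (2016).
19. J. Salez. Cutoff for non-negatively curved diffusion processes. arXiv:2501.01304.
20. F.-Y. Wang. Integration by parts formula and shift Harnack inequality for stochastic equations. *Ann. Probab.* 42 (2014).
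21. J. Yang, G. O. Roberts, J. S. Rosenthal. Optimal scaling of random-walk Metropolis algorithms on general target distributions. *Stochastic Process. Appl.* 130 (2020), 6094–6132.
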